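# The grid theorem for all matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Johnson, Robertson and Seymour that every matroid of sufficiently large branch-width has one of four minors: a large uniform matroid $U_{n,2n}$, the cycle matroid of a large grid, the bicircular matroid of a large grid, or the dual of the last. No representability is assumed. We deduce the branch-depth conjecture of DeVos, Kwon and Oum. We also deduce that a class of matroids with decidable monadic second-order theory has bounded branch-width, unless every uniform matroid is a minor of one of its members.

## 1. Introduction

Hliněný's theorem [12] and its extensions by Funk, Mayhew and Newman [3, 4] make monadic second-order properties tractable on many classes of matroids, provided that branch-width is bounded. For graphs, the grid theorem of Robertson and Seymour [15] says exactly when that hypothesis holds. Seese [17] used it to show that the hypothesis is necessary for decidability. The theory in [3, 4] reaches beyond matroids representable over a finite field, and in that generality the grid theorem has been a conjecture. We prove it.

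Let $G_n$ be the $n\times n$ grid. In the *bicircular matroid* $\mathrm{Bic}(G)$, a set of edges is independent if each of its components contains at most one cycle.

**Theorem 1.** *For every $n$ there is $k$ such that every matroid of branch-width at least $k$ has a minor isomorphic to $U_{n,2n}$, $M(G_n)$, $\mathrm{Bic}(G_n)$ or $\mathrm{Bic}(G_n)^*$.*

All four families have unbounded branch-width. So the theorem characterises the minor-closed classes of bounded branch-width.

**Previous results.** Theorem 1 was conjectured by Johnson, Robertson and Seymour; see [7, 8]. To my knowledge, the strongest earlier result is that of Geelen, Gerards and Whittle [7]. They proved it for matroids representable over a fixed finite field, and more generally for matroids that exclude a fixed line $U_{2,q+2}$ and its dual as minors. Only the outcome $M(G_n)$ is needed there. Their hypothesis fails for all bicircular matroids taken together, for transversal matroids, and for matroids representable over an infinite field.

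We derive two consequences. Let $F_n$ be the fan: an $n$-vertex path plus a vertex adjacent to all of it.

**Corollary 2.** *For every $n$, every matroid of sufficiently large branch-depth has an $M(F_n)$- or $U_{n,2n}$-minor.*

This was conjectured by DeVos, Kwon and Oum [1]. Gollin, Hendrey, Mayhew and Oum [11] proved it for bounded branch-width, for a fixed finite field, and for quasi-graphic matroids.

**Corollary 3.** *Let $\mathcal M$ be a class of matroids with decidable monadic second-order theory. Then $\mathcal M$ has bounded branch-width, or every uniform matroid is a minor of a member of $\mathcal M$.*

Hliněný and Seese [13] proved this over a fixed finite field. Corollary 3 gives a converse to the decidability theorem of [3]: a definable pigeonhole class that excludes a uniform minor has a decidable theory if and only if it has bounded branch-width.

**Outline.** We study *patterns*, which are homogeneous sequences inside a hypothetical counterexample. Section 4 shows that connected patterns have bounded *weight*. Sections 5–7 place a pattern of maximum weight inside a highly connected matroid and find a separation that cannot exist. The proof uses compactness and gives no explicit bound on $k$.

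The use of highly connected excluded minors and of nested separations follows [7]. Growing a homogeneous structure inside a highly connected host is in the spirit of [10]. Growing balls around a homogeneous sequence was suggested by [2].

## 2. Tools

We follow Oxley [14]. Write $\lambda(X)=r(X)+r(E-X)-r(E)$ and $\kappa(S,T)=\min\{\lambda(X):S\subseteq X\subseteq E-T\}$. We abbreviate $X\cup\{z\}$ to $X+z$. Besides the theorems of Ramsey, Hall and Rado, we use three results.

* **(T1)** (Tutte [18].) If $e\notin S\cup T$, then $\kappa(S,T)$ is unchanged in at least one of $M\backslash e$ and $M/e$.
* **(T2)** (Geelen and Kabell [9].) For all $a,m$, every matroid of sufficiently large rank with no $U_{a,2a}$-, $M(K_m)$- or $\mathrm{Bic}(K_m)$-minor has two disjoint cocircuits.
* **(T3)** (Geelen, Gerards, Robertson and Whittle [6]; their connectivity lemma together with their size bound.) Every excluded minor for branch-width at most $k$, where $k\ge2$, satisfies
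$$\min(|X|,|E-X|)\le 6^{\lambda(X)}\quad\text{for all }X\subseteq E.\tag{1}$$

**Standing assumption.** Suppose that Theorem 1 fails for $n$, and put $s=n+1$. Consider the matroids $M$ satisfying (1) such that neither $M$ nor $M^*$ has a $U_{s,2s}$-, $M(G_s)$- or $\mathrm{Bic}(G_s)$-minor. Since $M(G_s)^*$ has an $M(G_n)$-minor, (T3) shows that there are arbitrarily large such $M$.

Let $\mathcal C$ be the class of their minors. It is closed under minors and duality, and each member is a minor of a member satisfying (1). We derive a contradiction by the end of Section 7.

### Matroids as matrices

This calculus is that of linking systems [16] and twisted matroids [5].

A *based matroid* is a matroid $M$ with a chosen basis $B$. Elements of $B$ are *rows*, and the other elements are *columns*. Duality exchanges rows and columns. Put $M[X]=(M/(B-X))|X$, with basis $B\cap X$. Every based minor of $M$ has this form for a suitable $B$. Define
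$$\rho(U,V)=r\big((B-U)\cup(V-B)\big)-|B-U|.$$
For a matroid represented by $[I\,|\,A]$, this is the rank of the submatrix of $A$ on the rows in $U$ and the columns in $V$. In every matroid it is unchanged on passing to $M[X]$ with $X\supseteq U\cup V$. For disjoint $U,V$, put
$$\iota(U,V)=\rho(U,V)+\rho(V,U)=\lambda_{M[U\cup V]}(U).$$

A row $x$ and a column $y$ are *adjacent* if $\rho(x,y)=1$. This defines the fundamental graph. A set $X$ is connected in this graph exactly when $M[X]$ is connected. Two sets are *anticomplete* if no edge joins them.

In the following rules, $R$ denotes a set of rows and $C$ a set of columns. We call $R$ *independent on* $C$ if $\rho(R,C)=|R|$.

**(A1)** Both $\rho(\cdot,C)$ and $\rho(R,\cdot)$ are matroid rank functions. Their loops are the elements anticomplete to $C$ and to $R$, respectively. Submodularity of $r$ gives
$$\rho(R_1,C_1)+\rho(R_2,C_2)\ge\rho(R_1\cup R_2,C_1\cap C_2)+\rho(R_1\cap R_2,C_1\cup C_2).$$

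**(A2)** If $R_2$ is anticomplete to $C_1$, then
$$\rho(R_1\cup R_2,C_1\cup C_2)\ge\rho(R_1,C_1)+\rho(R_2,C_2).$$
To see this, apply (A1) to $(R_1\cup R_2,C_1\cup C_2)$ and $(R_2,C_1)$.

**(A3)** A set $P$ is *nonsingular* if $B\triangle P$ is a basis. Equivalently, $\rho(P,P)=|P|/2$. A nonsingular set has a perfect matching, by Hall's theorem. A set with a unique perfect matching is nonsingular, by (A2).

*Pivoting* on a nonsingular set $P$ replaces $B$ by $B\triangle P$. Afterwards, $W$ is nonsingular exactly when $W\triangle P$ was. For $R,C$ disjoint from $P$, the new rank is
$$\rho'(R,C)=\rho(R\cup P,C\cup P)-|P|/2.$$
It differs from $\rho(R,C)$ by at most $|P|/2$. It equals $\rho(R,C)$ if $R$ or $C$ is anticomplete to $P$. By (A1), it is always at least $\rho(R,C)-\rho(P,C)$.

**(A4)** Suppose $U+z$ is disjoint from $V$. Say that $U$ *spans $z$ on $V$* if $\iota(U+z,V)=\iota(U,V)$. This is closure in the matroid with rank function $\iota(\cdot,V)$. By (A1), it persists when $V$ is replaced by a subset. If $\iota(U,V_0)=|U|$, two further rules hold.

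* *Gluing.* If $U$ spans $z$ on $V_0\cup V_1$ and on $V_0\cup V_2$, then it spans $z$ on $V_0\cup V_1\cup V_2$.
* *Vanishing.* If $U$ spans $z$ on $V_0\cup V_1$ and $z$ is anticomplete to $V_0$, then $z$ is anticomplete to $V_1$.

Both follow because $U$ spans $z$ on $V_0\cup V_1$ exactly when $V_0$ spans $V_1$ on $U+z$.

**(A5)** If $\kappa(S,T)=t$, then for some basis there are $t$ rows $H\subseteq S$ and $t$ columns $K\subseteq T$ with $H\cup K$ nonsingular. Indeed, (T1) gives a minor on $S\cup T$ with $\lambda(S)=t$. A basis of this minor that contains a basis of $S$ has $\rho(T,S)=0$, so $\rho(S,T)=t$.

## 3. Patterns

A *pattern* has a finite set $\Pi$ of *parameters* and a finite set $\Sigma$ of *letters*, each declared to be a row or a column. Its *body* is $\Sigma\times\mathbb Q$. We write $a_i=(a,i)$ for the *copy* of $a$ at *position* $i$, and $A_I=A\times I$.

Each finite subset of $\Pi\cup\Sigma_{\mathbb Q}$ carries a based matroid in $\mathcal C$, and these are compatible under the operation $M[\,\cdot\,]$. We require *homogeneity*: an order-preserving change of positions, fixing $\Pi$, is an isomorphism. Extend $\rho$ and $\iota$ to infinite sets by taking suprema.

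Any open interval can replace $\mathbb Q$. So we may restrict a pattern to an interval, discard letters, and make finitely many discarded elements into parameters.

* The *weight* of a pattern is $\iota(\Pi,\Sigma_{\mathbb Q})$. By discarding parameters, we may make it equal to $|\Pi|$.
* Distinct letters $a,b$ are *tied* if $\iota(a_{\mathbb Q},b_{\mathbb Q})=\infty$. The pattern is *connected* if the ties form a connected graph on $\Sigma\neq\emptyset$.
* The pattern is *ordered* if $\iota(\Sigma_I,\Sigma_J)=\infty$ for some disjoint $I,J\subseteq\mathbb Q$.
* It is *triangular* if no row at a position $j$ is adjacent to a column at a position $i<j$. Its *degree* is then $\rho(\Sigma_{<0},\Sigma_{>0})$.

Duality, combined with reversing the order, preserves these notions.

**Lemma 4 (extraction).** *Fix $l$. Suppose that for arbitrarily large $L$ we have a based matroid in $\mathcal C$ and a sequence of $L$ $l$-tuples of its elements. Then there is a pattern formed by tuples $\tau_i$ $(i\in\mathbb Q)$ such that every finite increasing sequence of the $\tau_i$ is isomorphic, as a labelled based matroid, to a subsequence of a given sequence. Constant coordinates are parameters, and the others are letters.*

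*Proof.* For each $m$, a sequence of $m$ tuples has finitely many possible isomorphism types, including equalities between entries. Ramsey's theorem and compactness give a homogeneous sequence indexed by $\mathbb Q$. If entries at two different positions coincide, homogeneity forces their coordinates to be constant. Finally, identify coordinates that always coincide. ∎

In particular, connected patterns exist, since $\mathcal C$ has arbitrarily large members.

**Lemma 5.** *If $a$ is a letter, $I$ is an open interval, and $V$ has no element at a position in $I$, then $\iota(a_I,V)<s$.*

*Proof.* By duality, let $a$ be a column. If $s$ rows of $V$ are independent on $a_I$, then by homogeneity they are independent on every $s$ elements of $a_I$. This gives a $U_{s,2s}$-minor. ∎

So degrees are finite.

**Lemma 6.** *Every pattern can be replaced by a triangular pattern with the same letters and ties and at least the same weight. The new pattern is ordered if the old one was.*

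*Proof.* The number $d=\rho(\Sigma_{>0},\Sigma_{<0})$ is finite by Lemma 5. Choose a nonsingular set $P$ of $d$ rows at positions greater than $1$ and $d$ columns at negative positions. Pivot on $P$, add it to the parameters, and restrict to $(0,1)$.

If $x$ is a row at $j$ and $y$ is a column at $i<j$, then $\rho(P+x,P+y)\le d$ before the pivot. So $x,y$ are nonadjacent afterwards. Ranks within the body change by a bounded amount. Adding $P$ does not decrease the weight, and pivoting among parameters does not change it, because the weight is a supremum of values of $\lambda$. ∎

In a triangular pattern, (A2) shows that a row letter $a$ and a column letter $b$ are tied exactly when $a_i,b_j$ are adjacent for some $i\le j$. Call them *linked* if $a_i,b_j$ are adjacent for $i<j$. Being ordered, having positive degree, and having a link are equivalent.

If a connected triangular pattern has a link $ab$, then *the fundamental graph of its body is connected*. Indeed, $\{a,b\}_{\mathbb Q}$ is connected, and each further tie joins every copy of a new letter to a copy of an old one.

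**Lemma 7.** *Let $\Sigma'$ be a component of the graph of ties of a pattern. Let $Y=\Sigma'_{\mathbb Q}$, and let $Z$ consist of all other elements. Then some connected pattern has body isomorphic to $Y$ and weight $\iota(Y,Z)$.*

*Proof.* No tie leaves $\Sigma'$, so $\iota(Y,Z)$ is finite. Choose a finite $Z_0\subseteq Z$ that spans $Z$ on $Y$, and an open interval $I$ avoiding its positions. By (A4) and homogeneity, $\iota(\Sigma'_I,Z_0)=\iota(\Sigma'_I,Z)=\iota(Y,Z)$. ∎

## 4. Connected patterns have bounded weight

By (T2), there is $\gamma$ such that every member of $\mathcal C$ of rank at least $\gamma$ has two disjoint cocircuits.

**Lemma 8.** *A connected triangular pattern of degree $d$ has weight at most $2(s\gamma+d)$.*

*Proof.* By duality it suffices to prove $\rho(\Pi,\Sigma_{\mathbb Q})\le s\gamma+d$.

*The case $d=0$.* The sets $X_i=\Sigma_{\{i\}}$ are connected and pairwise anticomplete. Let $m=\rho(\Pi,X_0)$. There are $m$ letters whose copies span all columns of the body on $\Pi$. So Lemma 5 gives $\rho(\Pi,\Sigma_{\mathbb Q})\le sm$. We show that $m<\gamma$.

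Choose $m$ rows $H\subseteq\Pi$ independent on $X_0$, and let $Q$ be the matroid on $X_0$. For each circuit $C$ of $Q$, fix $e^C\in C$ and a set $I_C$ of $2m$ nonzero positions, with these sets disjoint. Take the matroid on the union of $H$, $X_0$ and the sets $X_i$ at all chosen positions. Contracting $H$ in it gives a direct sum of copies of $Q$.

At each $i\in I_C$, contract the copy of $C-e^C$ and delete the rest of $X_i$ except $e^C_i$. The contracted set is skew to everything outside $X_i$, so these operations do not interfere with one another. Call the result $N$. Then $H$ is a basis of $N\backslash X_0$, the set $X_0$ spans $H$, and $(N/H)|X_0=Q$.

Suppose that $N\backslash X_0$ has two disjoint cocircuits. Then it is covered by two of its hyperplanes, $F_1$ and $F_2$. Call a circuit of $Q$ *$k$-free* if it is independent in $N/F_k$.

No circuit $C$ is both 1-free and 2-free. To see this, note that some $F_k$ contains $m$ of the elements $e^C_i$. If we perform the operation for $C$ at position $0$ as well, homogeneity shows that the $e_i^C$ with $i\in I_C+0$ form a uniform matroid of rank at most $m$. So $F_k$ then spans $e_0^C$, and $C$ is not $k$-free.

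The matroid $Q$ arises from $N/F_k$ by contracting one nonloop element spanned by $X_0$, and restricting to $X_0$. Comparing ranks gives two facts.

1. Every basis of $Q$ has a $k$-free fundamental circuit.
2. If a set of nullity two in $Q$ contains two circuits that are not $k$-free, then it contains no $k$-free circuit.

We finish with an argument in the style of Tutte's path theorem. Choose a basis of $Q$ and columns $u,v$ whose fundamental circuits $C_u,C_v$ are 1-free and 2-free respectively, with the distance from $u$ to $v$ minimum. Then $u\ne v$. Let a shortest path begin $u,x,w$. The circuit $C_w$ is not 1-free.

Pivot on $\{u,x\}$. The new fundamental circuit of $w$ is a third circuit in $C_u\cup C_w$, so it is 1-free by fact 2. If $w=v$, it is also 2-free by symmetry, which is impossible. Otherwise $C_v$ and the path from $w$ to $v$ survive the pivot, contradicting minimality. Hence $m<\gamma$.

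*The case $d>0$.* Let $m=\rho(\Pi,\Sigma_{\mathbb Q})$. Choose a finite connected subset $X$ of the body with $\rho(\Pi,X)=m$. Also choose a nonsingular set of $d$ rows followed by $d$ columns. Place copies of these two sets alternately, as $X_1,P_1,X_2,P_2,\ldots$, and pivot on $P=\bigcup P_i$. Consider a row $x\in X_i$ and a column $y\in X_j$.

* If $i=j$ and $x,y$ were adjacent, then $P+x+y$ was nonsingular by (A2).
* If $i>j$, then $P+x+y$ had no perfect matching.
* If $i<j$, the rows of $P_i$ spanned $x$ on all columns later than those rows, because the degree is $d$. Those rows and $x$ were anticomplete to the other columns of $P+y$. So $P+x+y$ was singular.

Thus the $X_i$ are now connected and pairwise anticomplete. Also $\rho'(\Pi,X_j)\ge m-\rho(P,X_j)\ge m-d$. Extraction and the first case give $m-d\le s\gamma$. ∎

Put $q=2s(\gamma+1)$. Lemmas 5, 6 and 8 give the following.

> **(2)** A connected pattern with only one row letter, or only one column letter, has weight at most $q$.

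It remains to bound the degree. A letter is *active* if it lies in a link. The *link graph* has the active letters as vertices and the links as edges.

**Lemma 9.** *If there is a connected triangular pattern of degree $d>0$, then there is one of degree at least $d$ whose link graph is connected.*

*Proof.* Discard the parameters. We show how to reduce the number of components of the link graph. Let $u^0,\ldots,u^k$ be a shortest path of ties between different components, with $u^0\in K_1$ and $u^k\in K_2$. Its inner letters are inactive and none of its edges is a link. So its copy at any one position is an induced path. Let $X_j$ be the copy of $\Sigma$ at position $3j$.

*Suppose $k$ is even.* By duality, let both ends be columns. Let $P_j$ be the copy of $\{u^0,\ldots,u^{k-1}\}$ at $3j+1$, and let $z_j$ be the copy of $u^k$ there. Pivot on every $P_j$. The rows of $P_j$ are inactive, so ranks within $\bigcup X_j$ do not change.

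Let $x$ be a row of $X_i$, where $i<j$. If its letter is linked to $u^0$, then $x$, $P_j$ and $z_j$ formed an induced path of even order. So $x$ is now adjacent to $z_j$. Rows anticomplete to $P_j$ keep their adjacency to $z_j$. Extraction from $(X_j,z_j)$ therefore gives the old pattern with one new letter, which is linked to both $K_1$ and $K_2$. The result is still triangular.

*Suppose $k$ is odd.* Say $u^0$ is a row and $u^k$ is a column. Choose letters $y$ linked to $u^0$ and $x$ linked to $u^k$. Write $x^j,y^j$ for their copies in $X_j$. Let $P_j$ be the copy of the whole path at $3j+1$, and let $z_j$ be the copy of $y$ at $3j+2$. The $P_j$ are pairwise anticomplete. Pivot on all of them.

By (A3), a rank $\rho(R,C)$ among the remaining elements changes only if $R$ contains a $K_2$-row and $C$ contains a $K_1$-column. An adjacency changes only if, in addition, some $P_j$ lies after the row and before the column. So triangularity and all old ties and links survive. The degree does not decrease, by (A2).

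Let $i<j$, and perform the pivot on $P_j$ last. Just before it, homogeneity shows that $x^i$ is adjacent to both or neither of $y^j,z_j$. In the first case, it remains adjacent to $y^j$. In the second, $x^i$, $P_j$ and $z_j$ form an induced path of even order, so $x^i$ becomes adjacent to $z_j$. Extraction from $(X_j,z_j)$ again merges $K_1$ and $K_2$.

In both cases inactive letters stay inactive, so the number of components falls. ∎

For a set $A$ of row letters and a set $A'$ of column letters in a triangular pattern, put $p(A,A')=\rho(A_I,A'_J)$, where $I<J$ are open intervals. This does not depend on $I,J$, and it satisfies the inequalities in (A1) and (A2).

Consider an induced path in the link graph. A *segment* is a subpath with an even number $2k$ of letters. If its rows are $A$ and its columns are $A'$, then $p(A,A')\ge k$ by (A2). Call the segment *rich* if $p(A,A')>k$.

**Lemma 10.** *An induced path in the link graph has at most $2q$ disjoint rich segments.*

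*Proof.* First consider one rich segment $(A,A')$. A *transversal* of a set of letters consists of one copy of each. Given $L$, let $D=A'_J$ for an open interval $J$ after all other positions to be used. We construct, in order of position, a copy $x$ of a letter of $A$ and transversals $R_1,C_1,\ldots,R_L,C_L$ of $A$ and $A'$ alternately, such that
$$R_{\le j}+x\ \text{ is independent on }\ C_{<j}\cup D.\tag{3}$$
Richness allows us to choose $R_1$ and $x$. Given $R_j$, choose any later $C_j$, followed by an open interval $I$ before $J$.

By Rado's theorem, a suitable $R_{j+1}\subseteq A_I$ exists if every $W\subseteq A$ satisfies
$$\rho\big((R_{\le j}+x)\cup W_I,\ C_{\le j}\cup D\big)>|R_{\le j}|+|W|.$$
Even without $x$, the left side is at least $|R_{\le j}|+p(W,A')$ by (A2). Also $p(W,A')\ge|W|$. So failure means that $p(W,A')=|W|$ and that $R_{\le j}\cup W_I$ spans $x$ on $C_{\le j}\cup D$. It then also spans $x$ on $C_{<j}\cup D$. On this last set, the copies of $W$ in $R_j$ span $W_I$, since $p(W,A')=|W|$. Hence $R_{\le j}$ spans $x$ there, contrary to (3). This completes the construction.

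The set $R_{<j}\cup C_{<j}$ is nonsingular. By (3), it stays nonsingular when we add $x$ and some column of $D$. By homogeneity, we may replace that column by the copy of its letter in $C_j$. Thus
$$R_{<j}+x\ \text{ is independent on }\ C_{\le j}.\tag{4}$$

Now suppose there are $2q+1$ disjoint rich segments. After reversing the path if necessary, $q+1$ of them begin with a row. They lie in a subpath $a^1b^1\cdots a^lb^l$, where the $a^i$ are rows. Partition this subpath into those segments and single pairs $a^ib^i$.

Perform the construction for all the rich segments, in common successive intervals of positions. Take arbitrary transversals for the single pairs. Let $R_j,C_j$ now denote the unions of the transversals, and let $H$ be the set of the $q+1$ rows $x$. The rows of a part are linked only to columns of that part or the preceding one. So (A2) and (4) show that $H\cup R_{<j}$ is independent on $C_{\le j}$.

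Pivot on $P=\bigcup_j(R_j\cup C_j)$. Let $c_j\in C_j$ be the copy of $b^l$, which is now a row. For $y\in R_i$, the set $P-\{c_j,y\}$ had a unique perfect matching if $i=j$, and none if $i<j$. So $c_j$ is now adjacent to all of $R_j$ and to none of $R_{<j}$.

In the old basis, extend $H\cup R_{<j}$ by rows of $R_j$ until it forms a nonsingular set with $C_{\le j}$. Then add all later $R_i\cup C_i$. The result is a nonsingular set $(P-R')\cup H$ with $R'\subseteq R_j$. Hence $\rho'(H,R_j)=q+1$. Extraction from $(H,c_j,R_j)$ contradicts (2). ∎

**Lemma 11.** *Induced paths in link graphs have bounded length.*

*Proof.* Otherwise, by Lemma 10, there are arbitrarily long induced paths with no rich segment. Every link on such a path has $p=1$. Each inner letter therefore has $p$-value $1$ or $2$ against its two neighbours. Call it *thin* or *thick* accordingly.

There cannot be both a thick column and a thick row. If there were, we would have a segment $a^1b^1\cdots a^kb^k$ with $k\ge2$ and with $b^1,a^k$ thick. Let $A,A'$ be its rows and columns. Pair $\{a^1,a^2\}$ with $b^1$, and $a^{i+1}$ with $b^i$ for $1<i<k$. Then (A2) gives $p(A,A'-b^k)\ge k$. By (A1),
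$$p(A,A')\ge p(A,A'-b^k)+p(a^k,A')-p(a^k,A'-b^k)\ge k+1,$$
so the segment is rich.

By duality, assume that all inner rows are thin. There is a subpath $a^1b^1\cdots b^{m-1}a^m$ of inner letters such that either $m=s$ and all its columns are thin, or it has $s$ thick columns.

For $1\le j\le s$, choose a copy $x_{ij}$ of $a^i$ and two copies $y_{ij},y'_{ij}$ of $b^i$, all at distinct positions. Order them by $j$, with rows before columns for each $j$, and with $y_{ij},y'_{ij}$ consecutive. Let $M$ be the matroid on these elements.

Define a graph $G$ with vertices $(i,j)$ for $1\le i\le m$ and $1\le j\le s$, and one *ground* vertex that plays the role of every $(i,0)$. The edge $x_{ij}$ joins $(i,j-1)$ to $(i,j)$. The edges $y_{ij},y'_{ij}$ join $(i,j)$ to $(i+1,j)$.

*The set $\delta$ of edges at a non-ground vertex $(i,j)$ is a cocircuit of $M$.* For $j=s$ it is a fundamental cocircuit. For $j<s$, let $R=\{x_{ij},x_{i,j+1}\}$ and let $C$ be the set of columns outside $\delta$. Since $a^i$ is thin, $\rho(R,C)=1$. Each row of $R$ has a neighbour in $C$, and adding a column of $\delta$ to $C$ raises $\rho(R,C)$ to $2$. By the definition of $\rho$, the complement of $\delta$ is a hyperplane.

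It follows that no circuit has a non-ground vertex of degree one, so forests are independent. Also
$$r(X)\le|V(X)|\quad\text{for every set }X\text{ of edges.}\tag{5}$$
To see this, delete the non-ground vertices outside $V(X)$ in decreasing order of $j$. Each deletion lowers the rank, which starts at $ms$.

*Suppose all columns are thin.* The $y_{ij}$, and the $x_{ij}$ with $j\ge2$, form $G_s$. The four edges of an inner face have rank $2+1=3$ by thinness, so they form a circuit. Any other cycle is split into two cycles by a path through its interior. By induction on the number of enclosed faces, these two are circuits. Eliminating an edge of the path shows that the original cycle is a circuit. So $M$ has an $M(G_s)$-restriction, a contradiction.

*Suppose $b^{i_1},\ldots,b^{i_s}$ are thick,* where $i_1<\cdots<i_s$. Let $G'$ consist of the edges $x_{i_k,j}$ with $j\ge2$ and the edges $y_{ij}$ with $i_1\le i<i_s$. It is a subdivision of $G_s$, and each of its cycles contains a thick edge.

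We claim that $M|E(G')=\mathrm{Bic}(G')$. By (5) and the absence of degree-one vertices in circuits, it suffices to show that no union $X$ of vertex-disjoint cycles of $G'$ is a circuit.

Suppose that one is, and choose a thick edge $y_{ij}$ from each of its cycles. Since $X-y_{ij}$ spans $y_{ij}$, it spans $y'_{ij}$ by homogeneity. Thickness makes $\{x_{ij},x_{i+1,j},y_{ij},y'_{ij}\}$ nonsingular. The chosen edges are vertex-disjoint. Ordering them by $j$ and applying (A2) shows that the union of the pairs $\{y_{ij},y'_{ij}\}$ is independent. Adding pendant edges from $X$ extends it to an independent set of size $|V(X)|=|X|$ in the closure of $X$. This is impossible.

So $M$ has a $\mathrm{Bic}(G_s)$-minor, a contradiction. ∎

**Proposition 12.** *Connected patterns have a finite maximum weight $\mu^*$.*

*Proof.* By Lemmas 6, 8 and 9, it suffices to bound the degree of a triangular pattern whose link graph is connected. For a set $A$ of letters of one type, let $w(A)$ be its $p$-value against all letters of the other type. Let $N(A)$ be its neighbourhood in the link graph.

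For a row letter $a$, restrict the pattern to the letters $N(a)+a$ at positive positions, and take rows at negative positions as parameters. Then (2) gives $w(N(a))\le q$. The same holds for column letters by duality.

Every $A$ has a subset $A_0$ with $|A_0|\le w(A)=w(A_0)$. By (A4), $N(A_0)=N(A)$. Hence $w(N(A))\le q\,w(A)$. A single letter has $w<s$, and the link graph has bounded diameter by Lemma 11. Iterating the inequality bounds the degree. ∎

## 5. Nested separations

**Lemma 13.** *For each $t$ there is $N=N(t)$ with the following property. Let $M\in\mathcal C$, and let $A_0\subset\cdots\subset A_N$ satisfy $\lambda(A_j)=t=\kappa(A_0,E-A_N)$ for all $j$. Then some $A_j-A_{j-1}$ has a partition in which every part has $\lambda\le\mu^*$ and every union of parts has $\lambda\le2t$.*

*Proof.* Put $Q_j=A_j-A_{j-1}$. By (A5), choose a basis with $t$ rows $H\subseteq A_0$ and $t$ columns $K\subseteq E-A_N$ such that $H\cup K$ is nonsingular.

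The rank $\rho(H,K)=t$ accounts for all of $\lambda(A_j)$. So rows outside $A_j$ are anticomplete to columns in $A_j$. Also $H$ spans the rows of $A_j$ on $E-A_j$, and $K$ spans the columns of $E-A_j$ on $A_j$. Thus any union $Q$ of components of the fundamental graph on $Q_j$ satisfies
$$\lambda(Q)=\iota(Q,H\cup K)\le2t.\tag{6}$$

Suppose the lemma fails for every $N$. Keeping one component of each $Q_j$, we obtain configurations as above in which each $Q_j$ is connected and $\lambda(Q_j)>\mu^*$. For each $N$, choose one with the fewest elements. It suffices to bound $|Q_j|$ independently of $N$. For then extraction gives a connected pattern of weight greater than $\mu^*$.

Call $P\subseteq Q_j$ *safe* if both $P$ and $H\cup K\cup P$ are nonsingular. Pivoting on a safe set gives another smallest configuration. Indeed, $\lambda$ and the matroid $M[Q_j]$ do not change, and by (A3) neither do the graphs on the other $Q_i$.

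*(a) The graph on $Q_j$ has at most $\mu^*+1$ vertices that are not cut vertices.* Some $\mu^*+1$ elements already witness $\iota(Q_j,H\cup K)>\mu^*$. Any other such vertex could be removed.

*(b) Every induced matching $x_iy_i$ $(1\le i\le t+1)$ in $Q_j$ has a nonempty safe submatching.* Let the $x_i$ be the rows. Draw an arc $i\to l$ if $x_i,y_l$ are adjacent after pivoting on $H\cup K$. A shortest directed cycle, possibly a loop, gives a safe submatching.

If there is no directed cycle, renumber so that there is no arc $i\to l$ with $l\ge i$. Put $C_i=\{y_l:l\ge i\}$. In the original basis, $H$ spans $x_i$ on $K\cup C_i$, and hence on $C_i$. By (A2),
$$\rho(H,C_i)=\rho(H+x_i,C_i)\ge\rho(H,C_{i+1})+1.$$
This gives $|H|\ge t+1$, a contradiction. So (b) holds.

Now suppose $Q_j$ is very large. By (a), a spanning tree has boundedly many leaves. So it has a long path of vertices that have degree two in the tree and are cut vertices of the graph. No non-tree edge joins the two sides of such a vertex. Hence the inner vertices of this path have degree two in the graph.

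Choose $t+\mu^*+1$ widely spaced edges on this path. By (b), applied after pivoting, a maximal safe submatching contains at least $\mu^*+1$ of them. Pivot on it. For each pivoted edge, the three-edge path centred on it becomes a four-cycle, and the ends of the pivoted edge are no longer cut vertices. This contradicts (a). ∎

## 6. An ordered connected pattern exists

**Proposition 14.** *Some connected pattern is ordered.*

*Proof.* Suppose not. A *half graph* of size $h$ consists of rows $x_1,\ldots,x_h$ and columns $y_1,\ldots,y_h$, with $x_i,y_j$ adjacent if $i<j$ and nonadjacent if $i>j$. By extraction, half graphs in based members of $\mathcal C$ have bounded size. Pivoting on an induced path with $2h$ vertices produces a half graph of size $h$, by (A3). So induced paths also have bounded length.

Take a connected triangular pattern of weight $\mu^*=|\Pi|$. Its *blocks* $X_i=\Sigma_{\{i\}}$ are connected and pairwise anticomplete. Write $X_I=\bigcup_{i\in I}X_i$ and $c=\mu^*+1$. Then $\iota(\Pi,X_I)=|\Pi|$ whenever $|I|\ge c$.

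For large $L$, realise $\Pi\cup X_1\cup\cdots\cup X_L$ in a based matroid $M\in\mathcal C$ satisfying (1). All constants below are independent of $L$ and $M$. Say that an element $z$ *fits* $I$ if $z\notin X_I$ and $\Pi$ spans $z$ on $X_I$.

**Step 1.** *For each $k$ there is $k'$ such that, for every $z$, every set of $k'$ indices has a $k$-element subset that $z$ fits.*

Otherwise, extraction with $z$ as an additional parameter gives weight greater than $\mu^*$.

**Step 2.** *After passing to a subsequence, still arbitrarily long, every $z$ fits a set $I(z)$ that omits at most a constant number $c'$ of indices.*

Fix a large $h$, and put $k=(h+1)c$. Call an increasing $2k$-tuple *split* if some element fits its first half and its second half, but not the whole.

Suppose that all $2k$-tuples from some set of $4k$ indices are split. Take consecutive groups $I_0<\cdots<I_h$ of $c$ indices in the middle of that set. The tuple centred between $I_l$ and $I_{l+1}$ gives an element $z_l$. It fits $I_0\cup I_j$ for $j\le l$. By gluing, it does not do so for $j>l$.

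By duality, assume that at least half of the $z_l$ are rows. Pivot on a nonsingular set made of all rows of $\Pi$ and some columns of $X_{I_0}$. For $j\ge1$, a row $z_l$ now has a neighbour in $X_{I_j}$ exactly when $j>l$. If $h$ is large, Ramsey's theorem gives a half graph that is too large.

So, by Ramsey's theorem, we may assume that no tuple is split. By Step 1, each $z$ fits an inclusion-maximal set $I(z)$ of size at least $2k$. If its complement is large, then $z$ also fits a $2k$-element set $J$ disjoint from $I(z)$. There are $k$-element subsets of $I(z)$ and of $J$ with one entirely before the other. Then $z$ fits their union, and by gluing it fits $I(z)\cup J$. This contradiction proves Step 2.

Call $z$ *null* if it is anticomplete to $X_{I(z)}$. Elements of blocks are null, and parameters are not. A null element has neighbours in at most $c'$ blocks. By vanishing, a non-null element has neighbours in all but at most $c+c'$ blocks.

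Let $K_i$ be the component containing $X_i$ in the graph induced by the null elements. Its diameter is bounded. Call $i$ *bad* if there is a non-null $z$ that $\Pi$ does not span on $K_i\cup X_{I(z)}$.

**Step 3.** *Each element lies in $K_i$ for boundedly many $i$, and boundedly many $i$ are bad.*

Extract a pattern from tuples consisting of $\Pi$, $X_i$, a shortest path in $K_i$ from $X_i$ to some $y_i$, and possibly a non-null element $z_i$. Take $Y,Z$ as in Lemma 7, for the component containing the letters of the blocks. Then $\iota(Y,Z)=\mu^*$, so $\Pi$ spans $Z$ on $Y$.

By vanishing, a null element in $Z$ is anticomplete to $Y$. So the whole path lies in $Y$. In particular $y_i$ is not constant. This proves the first assertion.

Next let $x$ belong to a block at a position greater than $1$. By maximality of $\mu^*$, the set $\Pi$ spans $x$ on the part of $Y$ at positions less than $1$. By vanishing, $x$ is anticomplete to that part. So each element of $Y$ is anticomplete to infinitely many blocks. Hence $z_i\in Z$, and $\Pi$ spans $z_i$ on $Y$.

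If many $i$ are bad, gluing lets us choose $y_i,z_i$ so that $\Pi$ does not span $z_i$ on $X_{I(z_i)}+y_i$. By gluing again, it does not span $z_i$ on $X_I+y_i$ for any $I$ of size $c+c'$. This contradicts the preceding paragraph and proves Step 3.

For large $L$, there are therefore at least $2(6^{\mu^*}+1)$ distinct components $K_i$ with $i$ not bad. Let $U$ be the union of $6^{\mu^*}+1$ of them. Null elements outside $U$ are anticomplete to $U$. By gluing, $\Pi$ spans every non-null element on $U$. Thus $\lambda(U)\le\mu^*$, contrary to (1). ∎

## 7. Proof of Theorem 1

Let $\mu\le\mu^*$ be the maximum weight of an ordered connected pattern. Take a triangular one of weight $\mu=|\Pi|$. Choose a finite connected subset of its body that has $\iota$-value $\mu$ against $\Pi$ and contains copies of both letters of a link.

Place successive copies $X_1,\ldots,X_{2L}$ of this set, and let $X$ be their union. Call $D_i=X_i\cup X_{i+1}$ a *window*. Windows are connected. The following properties hold.

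* **(P1)** $\iota(\Pi,X_i)=|\Pi|=\mu$.
* **(P2)** $\Pi$ spans $X-D_i$ on $D_i$.
* **(P3)** If $i<m<j$, then $\iota(X_i\cup X_j,\Pi\cup X_m)>\mu$.
* **(P4)** Extraction from monotone sequences of disjoint windows gives an ordered connected pattern.

Property (P2) follows from maximality of $\mu$. For (P3), some row of $X_m$ is anticomplete to $X_i$ but not to $X_j$. By vanishing, $\Pi$ does not span this row on $X_i\cup X_j$.

For (P4), take $l$ disjoint windows. By (A2), the copies of the two ends of any edge of a window have $\iota\ge l$. Also, the odd-numbered windows have $\iota\ge\lfloor l/2\rfloor$ against the even-numbered ones. These bounds give (P4), and they still do if reduced by a constant.

Realise $\Pi\cup X$ in a based matroid $M\in\mathcal C$ satisfying (1). Put $S=X_1\cup\cdots\cup X_L$ and $T=X-S$. By (1), $\kappa(S,T)\to\infty$ as $L\to\infty$. All constants below are independent of $L$ and $M$.

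### Step 1. Simplifying the elements spanned by the parameters

We change the basis, pass to a minor, and replace $\Pi$. This will preserve $\kappa(S,T)$ and (P1)–(P4), and will achieve the following.

* **(P5)** There is $F\subseteq E-X$ such that $\iota(U,V)\le\mu$ for all disjoint $U,V\subseteq F$. Moreover, for each $z\notin F\cup X$, there is a window on which $\Pi$ does not span $z$.

Let $F_0\supseteq\Pi$ be the set of elements outside $X$ that $\Pi$ spans on every window. By gluing, $\Pi$ spans $F_0$ on $X$.

While the remaining part of $F_0$ contains an edge $xy$, with $x$ a row, use (T1) to remove $x$ without changing $\kappa(S,T)$. Contracting $x$ is the operation $M[E-x]$. Deleting $x$ is the same operation after a pivot on $\{x,y\}$.

This process gives a basis $B'$ of the original $M$ with $B\triangle B'\subseteq F_0$, and an edgeless set $F_1\subseteq F_0$. With respect to $B'$, the minor $M[(E-F_0)\cup F_1]$ has the original value of $\kappa(S,T)$.

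Write $\iota'$ for values with respect to $B'$. The matroid $M[W]$ is the same for both bases whenever $F_0\subseteq W$. In particular $\iota'(F_0,X)=\mu$. Choose $\mu$ elements $\Pi'\subseteq F_0$ that span $F_0$ on $X$ with respect to $B'$. For $U\subseteq X$ and $V\subseteq E-(F_0\cup U)$,
$$\iota'(U,\Pi'\cup V)=\iota'(U,F_0\cup V)=\iota(U,F_0\cup V)=\iota(U,\Pi\cup V).$$
This preserves (P1)–(P3). It also preserves, for each element outside $F_0$, the windows on which it is spanned. Finally, it gives $\iota'(U,V)\ge\iota(U,V)-\mu$, which preserves (P4).

Put $F=F_1\cup\Pi'$. Every edge within $F$ meets $\Pi'$, so (P5) holds in $M[(E-F_0)\cup F]$. From now on, $M$, $E$, $B$ and $\Pi$ denote the new objects. We no longer need (1).

### Step 2. Balls around windows

Put $Y_i^0=D_i$. Obtain $Y_i^{k+1}$ from $Y_i^k$ by adding every element that $\Pi$ does not span on $Y_i^k$. These sets avoid $\Pi$. By (P5), the sets $Y_i^1$ cover $E-F$.

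By gluing, every $y\in Y_i^k$ has a *witness* $y_0,\ldots,y_k=y$. This means that $y_0\in D_i$, and each later $y_l$ either lies in $D_i+y_{l-1}$ or is not spanned by $\Pi$ on that set.

Extract a pattern from tuples consisting of $\Pi$, disjoint increasing windows $D_i$, witnesses from those windows, and any further coordinates. Take $Y,Z$ as in Lemma 7, for the component containing the letters of $D_i$. By (P4) and maximality of $\mu$,
$$\iota(Y,Z)=\mu=\iota(D_i,\Pi).$$
Hence $\Pi$ spans $Z$ on $Y$, and $D_i$ spans $Y$ on $Z$. By induction along a witness, *the whole witness lies in $Y$*.

Let $R_i$ be the smallest interval of indices containing every $j$ with $Y_i^3\cap Y_j^1\ne\emptyset$. Note that $i\in R_i$.

**Claim A.** *There is a constant $b$ such that every index lies in at most $b$ of the intervals $R_i$.*

*Proof.* Otherwise we find arbitrarily many disjoint windows $D_i$ on one side of a block $X_m$, with elements $z_i\in Y_i^3\cap Y^1_{j(i)}$, where $D_{j(i)}$ is on the other side of $X_m$. Passing to a subsequence, we may assume that the $D_{j(i)}$ are all equal, or are disjoint and monotone.

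Extract as above, including $X_m$, $D_{j(i)}$ and a witness for $z_i$. Then $z_i\in Y$ and $\Pi\cup X_m\subseteq Z$. By (P4), $D_{j(i)}$ lies entirely in $Y$ or entirely in $Z$. The first case contradicts (P3).

In the second case, $D_i$ spans $z_i$ on $D_{j(i)}$. By (P2), $\Pi$ spans $D_i$ there. So $\Pi$ spans $z_i$ on $D_{j(i)}$, contrary to $z_i\in Y_{j(i)}^1$. ∎

A set *splits* another if it contains some, but not all, of it.

**Claim B.** *For every $w$ there is $c(w)\ge1$ with the following property. If $\Pi\cup X\subseteq E'\subseteq E$ and $\lambda_{M[E']}(A)\le w$, then $A$ splits at most $c(w)$ of the sets $Y_i^1\cap E'$.*

*Proof.* Otherwise choose arbitrarily many disjoint windows and elements $y_i\in Y_i^1\cap E'$ such that $A$ splits each tuple $(D_i,y_i)$ in the same way. In the extracted pattern, all these coordinates lie in one component of ties. So a letter in $A$ is tied to a letter outside $A$. This contradicts the bound $w$. ∎

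### Step 3. Many small separations

Put $t=5\mu^*+1$ and $c=c(2t)$. With $N(t)$ as in Lemma 13, choose
$$r>2+c+2c(2c+1)N(t).$$
Then take $L$ sufficiently large.

By (A5), there is $S_0\subseteq S$ of size $\kappa(S,T)$ such that $\kappa(S',T)=|S'|$ for every $S'\subseteq S_0$. Call $i<L$ a *source* if $X_i$ meets $S_0$. Put $g=(b+1)(2r+1)$. We may assume that $[1,L-1]$ has at least $tg^{b+1}$ sources.

Divide this interval into $g$ subintervals, sharing the sources as equally as possible. If some $R_i$ contains a subinterval but not the whole interval, repeat inside that subinterval. Each repetition increases the number of $R_i$ containing the current interval. So by Claim A there are at most $b$ repetitions.

At the end, at most $b$ indices $i$ have an $R_i$ that contains one of the $g$ subintervals. Choose $2r+1$ consecutive subintervals $J_{-r},\ldots,J_r$ that avoid these indices. Each contains at least $t$ sources, and
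$$R_i\subseteq J_{a-1}\cup J_a\cup J_{a+1}\qquad(i\in J_a,\ |a|<r).\tag{7}$$

Choose $t$ elements $S'\subseteq S_0$ in blocks indexed by $J_0$. Put $W_a=\bigcup_{i\in J_a}Y_i^1$. By (7), $W_a$ avoids $S'\cup T$ when $2\le|a|<r$.

**Claim C.** *For $2\le a<r$, the set $E-(W_a\cup W_{-a})$ has a partition $(U,V)$ with $S'\subseteq U$, $T\subseteq V$ and $\iota(U,V)\le3\mu$.*

*Proof.* Put $W=W_a\cup W_{-a}$ and $I=J_{-a+1}\cup\cdots\cup J_{a-1}$. Define
$$U_1=\Big(\bigcup_{i\in I}Y_i^1\Big)-W,\qquad U=\Big(\bigcup_{i\in I}Y_i^2\Big)-W,\qquad V=E-(U\cup W).$$
By (7), $S'\subseteq U$ and $T\subseteq V$.

Every element outside $F$ lies in some $Y_j^1$. So (7) also gives $Y_i^3-F\subseteq U_1\cup W$ for $i\in I$. Thus $U-U_1\subseteq F$, and $V-F$ avoids every $Y_i^3$ with $i\in I$.

By gluing along the blocks shared by consecutive windows, $\Pi$ spans $V-F$ on $U$. Likewise, $\Pi$ spans $V$ on $U_1$. Using (P5) for the last term, we get
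$$\iota(U,V)\le\iota(U,V-F)+\iota(U_1,V\cap F)+\iota(U-U_1,V\cap F)\le3\mu.\qquad∎$$

### Step 4. The contradiction

Choose a minimal $E'\supseteq\Pi\cup X$ such that $M'=M[E']$ has $\kappa_{M'}(S',T)=t$. Write $\lambda'=\lambda_{M'}$ and $W_a'=W_a\cap E'$. Consecutive windows overlap. So Claim B shows that a set with $\lambda'\le2t$ splits at most $c$ of the $W_a'$.

For $2\le|a|<r$, call $a$ *good* if there is $Q$ with
$$W_a'\subseteq Q\subseteq E'-(S'\cup T)\quad\text{and}\quad\lambda'(Q)\le\mu^*.$$
Otherwise call $a$ *bad*. We show that at most $c+2c(2c+1)N(t)$ indices are bad.

If $W_a'\subseteq X$, then (P2) gives $W_a'=\bigcup_{i\in J_a}D_i$. By gluing, $\Pi$ spans the rest of $E'$ on this set, so $a$ is good. Hence each bad $W_a'$ contains an element outside $\Pi\cup X$.

Call $A$ a *minimum cut* if $S'\subseteq A\subseteq E'-T$ and $\lambda'(A)=t$. By submodularity, minimum cuts are closed under union and intersection. Take a maximal chain $S'=A_0\subset\cdots\subset A_m$ of them, and call the sets $A_j-A_{j-1}$ *steps*.

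Each $z\in E'-(\Pi\cup X)$ forms a step by itself. Indeed, minimality of $E'$ gives a set $A$ separating $S'$ from $T$ with $\lambda_{M[E'-z]}(A)<t$. Then both $A$ and $A+z$ are minimum cuts. If $z$ is in step $j$, intersect both with $A_j$ and take the union with $A_{j-1}$. The resulting minimum cuts differ only in $z$. By maximality of the chain, the step is $\{z\}$.

Suppose there are more bad indices than claimed. Discard the at most $c$ for which $A_m$ splits $W_a'$. For each remaining one, $A_m$ meets $W_a'$ and so contains it. Assign to $a$ the interval of steps from the first to the last that meets $W_a'$.

This interval has at least two steps, because $W_a'$ properly contains a singleton step. So if it includes step $j$, then $A_{j-1}$ or $A_j$ splits $W_a'$. Each step therefore lies in at most $2c$ intervals. Hence $(2c+1)N(t)$ of the intervals are pairwise disjoint.

We obtain a subchain with $N(t)$ successive differences, each containing $2c+1$ bad sets $W_a'$. Lemma 13 partitions one of these differences into parts with $\lambda'\le\mu^*$. No bad $W_a'$ lies in a single part. So a uniformly random union of parts splits each of these $2c+1$ sets with probability at least $1/2$. Some union of parts then splits more than $c$ of them, although it has $\lambda'\le2t$. This contradiction proves the bound on bad indices.

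By the choice of $r$, there is $a$ such that both $a$ and $-a$ are good, witnessed by sets $Q$ and $Q'$. Take $(U,V)$ from Claim C. The set $A=(U\cap E')-(Q\cup Q')$ contains $S'$ and avoids $T$. But
$$\lambda'(A)\le\iota(U,V)+\lambda'(Q)+\lambda'(Q')\le3\mu+2\mu^*<t.$$
This contradicts $\kappa_{M'}(S',T)=t$, and proves Theorem 1. ∎

## 8. Proofs of the corollaries

Every planar graph $G$, with loops and parallel edges allowed, is obtained from a large grid by deletions and by contractions of non-loop edges. So $M(G)$ is a minor of $M(G_m)$, and $\mathrm{Bic}(G)$ is a minor of $\mathrm{Bic}(G_m)$, for large $m$.

**Proof of Corollary 2.** By [11, Theorem 1.2], a matroid of branch-depth at least $3(3w)^{2n}$ has an $M(F_n)$-minor or has branch-width greater than $w$. By Theorem 1, it suffices to find $M(F_n)$ in each of the three grid families.

The fan is planar. The matroid $M(F_n)$ is also the bicircular matroid of an $n$-vertex path with a loop at every vertex. Finally, $M(F_n)$ is a minor of $M(F_{n+1})^*$. ∎

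**Proof of Corollary 3.** Let $\mathcal N$ consist of the minors of members of $\mathcal M$ and their duals. Independence in $M/C\backslash D$, and in its dual, is definable with $C,D$ as set variables. So $\mathcal N$ has a decidable theory. If both conclusions fail, then Theorem 1 shows that $\mathcal N$ contains $M(G)$ for all planar $G$, or $\mathrm{Bic}(G)$ for all planar $G$.

In the first case, the binary members of $\mathcal N$ have unbounded branch-width. They also have a decidable theory, since excluding $U_{2,4}$ is definable. This contradicts the theorem of Hliněný and Seese [13].

In the second case, we use the encoding of graphs from [4]. Associate a graph with each matroid as follows. Its vertices are the two-element parallel classes. Two of them are adjacent if their union spans a nonloop element that lies in no parallel pair.

If $G$ is simple and $G^\circ$ is obtained by adding two loops at each vertex, then the graph associated with $\mathrm{Bic}(G^\circ)$ is $G$. This construction and planarity are both definable in monadic second-order logic. So the monadic second-order theory of planar graphs would be decidable, contrary to Seese [17]. ∎
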